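\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Az}{\mathscr{A}}
\newcommand{\QF}{\mathcal{Q}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ham}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Nrd}{Nrd}
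\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title[The Hasse principle for Fano fourfolds]{The Hasse principle fails for Fano fourfolds of Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over $\Q$, and over every number field with a real place, we construct a smooth Fano fourfold of geometric Picard number one which has points in all completions but no rational point, and no zero-cycle of odd degree. The obstruction is a transcendental Azumaya algebra on a finite cover of a symmetric determinantal quartic.
\end{abstract}
\maketitle

\section{Introduction}

A \textit{Fano variety} is a smooth, projective, geometrically connected variety $X$ whose anticanonical class is ample. If $X$ is defined over a number field $k$, it is said to violate the \textit{Hasse principle} when it has a point over every completion $k_v$ and no point over $k$. This happens already for cubic surfaces, as Swinnerton-Dyer showed in \cite{SD}. Manin \cite{MANIN} explained such failures by means of the Brauer group $\Br(X)$, and Colliot-Th\'el\`ene \cite{CT} conjectured that for rationally connected varieties, Fano varieties among them, there is no other explanation.

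Write $\overline X$ for the base change of $X$ to an algebraic closure of $k$. Modulo constants, the kernel of $\Br(X)\to\Br(\overline X)$ is $H^1(k,\Pic\overline X)$. This is the \textit{algebraic} part of the Brauer group, which accounts for the counterexamples among del Pezzo surfaces, and it vanishes when $\Pic\overline X\cong\Z$. Fano varieties of geometric Picard number one are therefore the most likely to satisfy the Hasse principle. Quadrics and Severi--Brauer varieties satisfy it. All smooth Fano complete intersections of dimension at least three are expected to, see \cite{PV}, and almost all Fano hypersurfaces of dimension at least three over $\Q$ do, by \cite{BLS}.

The remaining Brauer classes are called \textit{transcendental}. For a Fano variety $\Br(\overline X)$ is the torsion subgroup of $H^3(X(\C),\Z)$, the invariant of Artin and Mumford \cite{AM}. It is zero in dimension at most three, by the classification. Answering a question of Beauville, Ottem and Rennemo proved that it is not always zero.

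\begin{theorem}[{\cite[Theorem 1.1]{OR}}]\label{thm:OR}
In each even dimension $d\geq4$ there is a complex Fano variety of Picard number one with $H^3(X,\Z)\cong\Z/2$.
\end{theorem}

This leaves the arithmetic question open: does every Fano variety of geometric Picard number one satisfy the Hasse principle? As far as we know, no counterexample was known, nor any Fano variety on which a transcendental class obstructs the existence of rational points. The existence of a Brauer class of order two is far from sufficient, because the class obstructs only if its value is constant on $X(k_v)$ for every place $v$, including all places of bad reduction. Proposition~\ref{prop:choice} provides this control for a suitable family of fourfolds and leads to a negative answer.

\begin{theorem}\label{thm:main}
Let $k$ be a number field with a real place, for instance $k=\Q$. There exists a Fano fourfold $X$ over $k$ such that
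\begin{enumerate}[\rm(i)]
\item $\Pic\overline X=\Z\cdot K_X$;
\item $X(k_v)\neq\emptyset$ for every place $v$ of $k$;
\item $X(K)=\emptyset$ for every extension $K/k$ of odd degree, and in particular $X(k)=\emptyset$.
\end{enumerate}
The group $\Br(X)/\Br(k)$ has order two, and its generator is a transcendental class which obstructs the Hasse principle.
\end{theorem}

In dimension at most three, a Fano variety of geometric Picard number one has only constant Brauer classes. So four is the least dimension in which a Brauer--Manin obstruction can occur for such varieties and, if Colliot-Th\'el\`ene's conjecture holds, the least in which they can violate the Hasse principle. Our proof uses a real place and does not cover totally imaginary fields.

The first transcendental obstruction to the Hasse principle is due to Harari \cite{HARARI}, on conic bundle threefolds. Hassett and V\'arilly-Alvarado \cite{HV} found one on K3 surfaces of Picard number one, and we borrow from them the idea of using definite forms to make the invariant nontrivial at a real place. A transcendental obstruction to weak approximation on a Calabi--Yau double symmetroid is given in \cite{HHLV}. Our fourfolds are different from those of Theorem~\ref{thm:OR}, but we construct them and compute their topology by the method of \cite{OR}, as linear sections of a quotient by an orthogonal group.

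\textbf{The plan of the paper.} Section~\ref{sec:prel} gathers facts on quaternion algebras, together with two approximation lemmas. In Section~\ref{sec:geom} we attach a Fano fourfold and an Azumaya algebra to a net of quadric surfaces and three further quadratic forms. In Section~\ref{sec:arith} we write down the net, choose the three forms in Proposition~\ref{prop:choice}, and prove Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prel}

\subsection{Quadratic forms and quaternion algebras}
Let $\QF\cong\Z^{10}$ be the group of homogeneous polynomials of degree two in $\Z[x_1,x_2,x_3,x_4]$. For an abelian group $M$ and a ring $R$ we put $M_R=M\otimes R$.

Let $D$ be a quaternion algebra over a field $K$ of characteristic zero, and let $D^0$ be the space of its elements of reduced trace zero. Every $\alpha\in D^0$ satisfies $\alpha^2=-\Nrd(\alpha)\in K$. If $D=(a,b)$, the quadratic form $\alpha\mapsto\alpha^2$ on $D^0$ is $\langle a,b,-ab\rangle$.

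\begin{defn}
For a linear map $\varphi\colon K^4\to D^0$, let $\varphi^2\in\QF_K$ be the form $x\mapsto\varphi(x)^2$. A form $q\in\QF_K$ \emph{comes from $D$} if $q=\varphi^2$ for some such $\varphi$.
\end{defn}

\begin{remark}\label{rem:forms}
Every form of rank three has a nonzero multiple which comes from a quaternion algebra, since $-abc\,\langle a,b,c\rangle\cong\langle -bc,-ac,-ab\rangle$. A real form comes from $M_2(\R)$ if and only if it has at most two positive eigenvalues and at most one negative eigenvalue. It comes from the Hamilton algebra $\Ham$ if and only if it is negative semidefinite of rank at most three.
\end{remark}

Let $F$ be a finite field, $F'$ its quadratic extension and $\sigma$ the conjugation of $F'/F$. An element of $\QF_F$ is a \textit{norm form} if it equals $\psi\psi^\sigma$ for a linear form $\psi$ with coefficients in $F'$. As the norm $F'\to F$ is surjective, scalar multiples of norm forms are norm forms. In particular $\delta m^2$ is a norm form for every $\delta\in F$ and every linear form $m$ over $F$.

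\begin{lemma}\label{lem:division}
Let $K$ be a finite extension of $\Q_p$, with ring of integers $O$, uniformizer $\pi$ and residue field $F$. Suppose that $q\in\QF_O$ comes from the quaternion division algebra $D$ over $K$, and let $\bar q\in\QF_F$ be its reduction.
\begin{enumerate}[\rm(i)]
\item One has $\bar q=\delta m^2$, where $m$ is a linear form over $F$, possibly zero, and $\delta\in F^*$ is a nonsquare if $p$ is odd.
\item If $\bar q=0$, the reduction of $q/\pi$ is a norm form.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the structure of $D$ described in \cite[Chapter 13]{VOIGHT}. The elements of integral reduced norm form a local ring $O_D$ with residue field $F'$. Its maximal ideal is $\Pi O_D$, where $\Nrd(\Pi)$ is a uniformizer of $K$. The standard involution of $D$ induces $\sigma$ on $F'$. Hence, for $\alpha_1,\dots,\alpha_4\in O_D$, the form $\Nrd(\sum\alpha_jx_j)$ reduces to $\psi\psi^\sigma$ with $\psi=\sum\bar\alpha_jx_j$.

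Write $q=-\Nrd(\sum\alpha_jx_j)$ with $\alpha_j\in D^0$. Since $q$ is integral, the $\alpha_j$ belong to $O_D$. Their reductions lie in the kernel of the trace $F'\to F$, which is a line $F\theta$. So $\psi=\theta m$ with $m$ defined over $F$, and $\bar q=-\theta\theta^\sigma m^2=\theta^2m^2$. If $p$ is odd then $\theta\notin F$, so $\theta^2$ is a nonsquare in $F$. This proves (i).

If $\bar q=0$, then $\alpha_j=\Pi\beta_j$ with $\beta_j\in O_D$. Thus $q/\pi$ is a unit multiple of $\Nrd(\sum\beta_jx_j)$, which proves (ii).
\end{proof}

\subsection{The Brauer--Manin obstruction}
Let $X$ be a Fano variety over a number field $k$ with points over all completions, and let $\Az$ be an Azumaya algebra on $X$. By global reciprocity, every $x\in X(k)$ satisfies
\begin{equation}\label{eq:reciprocity}
\sum_v\inv_v\Az(x)=0\quad\text{in }\Q/\Z.
\end{equation}
One says that $\Az$ \textit{obstructs the Hasse principle} if $\sum_v\inv_v\Az(x_v)\neq0$ for every family of points $x_v\in X(k_v)$. A class coming from $\Br(k)$ never does so. If $\Pic\overline X=\Z\cdot K_X$, then $H^1(k,\Pic\overline X)=0$, and the Hochschild--Serre spectral sequence gives an injection
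\begin{equation}\label{eq:injection}
\Br(X)/\Br(k)\hookrightarrow\Br(\overline X).
\end{equation}
A general reference for this material is \cite{CTS}.

\subsection{Approximation by integral points}
Let $k$ be a number field with ring of integers $\oo$. For a finite place $v$, let $\oo_v$ be the completion of $\oo$ and $\F_v$ the residue field. The first lemma is a qualitative form of Ekedahl's sieve \cite{EKEDAHL}. We include a proof of the version that we need.

\begin{lemma}\label{lem:sieve}
Let $Z\subset\Aff^N_\oo$ be a closed subset such that $Z_k$ has codimension at least two and $Z(\F_v)\neq\F_v^N$ for all finite places $v$. Let $S$ be a finite set of finite places. Fix a nonempty open set $\Omega_v\subset\oo_v^N$ for each $v\in S$, and a nonempty open cone $\Omega_v\subset k_v^N$ for each real place $v$. Then the points of $\oo^N$ which belong to all the $\Omega_v$, and whose reduction lies outside $Z$ at every finite place not in $S$, are Zariski dense in $\Aff^N_k$.
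\end{lemma}
\begin{proof}
Take a nonzero polynomial $f$ over $\oo$ vanishing on $Z$. Let $e$ be its degree and $f_e$ its leading form. By weak approximation, after clearing denominators, there is $b\in\oo^N$ which lies in all the cones and satisfies $f_e(b)\neq0$. The union of the lines of direction $b$ meeting $Z_k$ is not dense. Hence some nonzero polynomial $g$ vanishes on $Z_k$ and is invariant under translation by the multiples of $b$. Multiplying $g$ by a nonzero integer, we may assume that it has coefficients in $\oo$ and vanishes on $Z$.

Add to $S$ the places which divide $f_e(b)$ or satisfy $|\F_v|\leq e$. At each new place, let $\Omega_v$ consist of the points whose reduction is outside $Z$. By the Chinese remainder theorem, the points $a\in\oo^N$ with $g(a)\neq0$ and $a\in\Omega_v$ for all $v\in S$ are Zariski dense. Fix one of them, and consider $x=a+tb$ with $t\in\oo$.

If $v\notin S$ does not divide $g(a)=g(x)$, then the reduction of $x$ is outside $Z$. At each of the finitely many other finite places $v\notin S$, the polynomial $f(a+tb)$ in $t$ has degree $e<|\F_v|$ modulo $v$, so it does not vanish on all of $\F_v$. All the conditions at finite places therefore hold for $t$ in some class $t_0+M\oo$, where $M$ is a positive integer. The conditions at the real places hold for $t=t_0+nM$ when the integer $n$ is large. So infinitely many points of the line are as required, and $a$ is in their Zariski closure.
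\end{proof}

\begin{lemma}\label{lem:positive}
Let $\mathfrak n\subset\oo$ be a nonzero ideal and let $\bar g\in\SL_3(\oo/\mathfrak n)$. The lifts of $\bar g$ to $\SL_3(\oo)$ whose entries are nonnegative at every real place are Zariski dense in $\SL_3$.
\end{lemma}
\begin{proof}
The ring $\oo/\mathfrak n$ is semilocal, so $\bar g$ is a product of elementary matrices. Every residue class contains a totally positive element, and this gives one lift $g_0$ of the required kind. Let $M\in\mathfrak n$ be a positive integer, and let $\Gamma$ be the monoid generated by the elementary matrices with off-diagonal entry $M$. All the elements of $g_0\Gamma$ are lifts of the required kind. The Zariski closure of $\Gamma$ is a monoid containing the six root subgroups, so it is $\SL_3$.
\end{proof}

\section{The geometric setting}\label{sec:geom}

In this section $k$ is a subfield of $\C$. Let $H=\Hom(k^4,\mathfrak{sl}_2)$, viewed as an affine space of dimension $12$. The group $G=\PGL_2\times\Gm$ acts on $H\times\Aff^3$ by
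$$(g,t)\cdot(\varphi,y)=(t\,\Ad(g)\circ\varphi,\;ty).$$
Consider the projective quotient
$$T=\Proj k[H\times\Aff^3]^{\PGL_2}.$$
The adjoint representation identifies $\PGL_2$ with $\SO(\mathfrak{sl}_2)$. By the first fundamental theorem for the special orthogonal group \cite[Theorem 2.9.A]{WEYL}, the ring of invariants is generated by $y_1,y_2,y_3$, the coefficients of $q=\varphi^2$, and the four $3\times3$ minors of $\varphi$. The square of each minor is a polynomial in the coefficients of $q$. It follows that $(\varphi,y)$ is semistable exactly when $(q,y)\neq0$, and that
$$\nu\colon T\to\PP(\QF_k\oplus k^3)=\PP^{12},\qquad(\varphi,y)\mapsto(q:y_1^2:y_2^2:y_3^2)$$
is a finite morphism. Let $U\subset H\times\Aff^3$ be the open set on which either $\rk q=3$, or $\rk q=2$ and $y\neq0$. It is the full preimage, in the semistable locus, of an open subset $T^\circ\subset T$.

\begin{lemma}\label{lem:torsor}
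The map $U\to T^\circ$ is a $G$-torsor, so $T^\circ$ is smooth of dimension $11$. The space $T^\circ(\C)$ is simply connected and $\pi_2(T^\circ(\C))\cong\pi_1(G(\C))=\Z/2\oplus\Z$.
\end{lemma}
\begin{proof}
Let $(g,t)$ fix a geometric point $(\varphi,y)$ of $U$. If $y\neq0$, then $t=1$. If $\rk q=3$, then $\varphi$ is surjective, so $t\Ad(g)$ is the identity; since $\Ad(g)$ is special orthogonal, $t^2=t^3=1$, and again $t=1$. Thus $\Ad(g)$ fixes the image of $\varphi$ pointwise. This image contains a nondegenerate plane, so $g=1$. All stabilizers being trivial, all orbits are closed in $U$, and the good quotient $U\to T^\circ$ is a torsor by Luna's slice theorem \cite{LUNA}.

If $\rk q\leq1$, the image of $\varphi$ is contained in a tangent plane to the nilpotent cone of $\mathfrak{sl}_2$. These planes form a one-dimensional family, so such maps $\varphi$ form a set of dimension at most $9$. Hence the complement of $U$ has codimension at least three, and $\pi_1(U(\C))=\pi_2(U(\C))=0$. The homotopy sequence of the torsor gives the last assertion.
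\end{proof}

The two factors of $G$ provide a quaternion Azumaya algebra $\Az$ and a line bundle $\sO(1)$ on $T^\circ$. We keep the same symbols for their restrictions. The $y_j$ are sections of $\sO(1)$, and $\nu^*\sO_{\PP^{12}}(1)=\sO(2)$. Since $\Gm$ acts with weight one on all $15$ coordinates and $\PGL_2$ has no nontrivial characters, $\omega_{T^\circ}=\sO(-15)$.

\begin{defn}
A linear subspace $\Lambda\subset\PP^{12}$ of dimension five is \emph{regular} if the scheme $X_\Lambda=\nu^{-1}(\Lambda)$ is contained in $T^\circ$ and is smooth of pure dimension four.
\end{defn}

The next proposition is proved in the same way as the corresponding statement in \cite{OR}.

\begin{prop}\label{prop:fano}
If $\Lambda$ is regular, then $X=X_\Lambda$ is a Fano fourfold with $\Pic\overline X=\Z\cdot K_X$ and $\Br(\overline X)\cong\Z/2$.
\end{prop}
\begin{proof}
We may take $k=\C$. The projective scheme $X$ is cut out transversally in $T^\circ$ by seven sections of $\sO(2)$. So $\omega_X=\sO(-1)$ by adjunction, and $\sO(1)$ is ample on $X$ because $\nu$ is finite.

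The family of all the $X_\Lambda$ is proper over the Grassmannian. Hence the regular subspaces form an open set, over which the family is smooth. This open set is connected, so by Ehresmann's theorem we may compute the topology of $(X,\sO(1))$ for a general $\Lambda$.

We use the following Lefschetz theorem \cite[Part II, Section 1.2]{GM}: if $Y$ is a smooth connected variety of dimension $n$, if $f\colon Y\to\PP^N$ has finite fibres, and if $\Lambda$ is a general linear subspace of codimension $c$, then $\pi_i(f^{-1}(\Lambda))\to\pi_i(Y)$ is bijective for $i<n-c$. Take $Y=T^\circ$, so that $n-c=4$. By Lemma~\ref{lem:torsor} and the Hurewicz theorem, $X$ is connected and simply connected, and $H_2(X,\Z)\cong\pi_1(G(\C))$. Therefore $H^2(X,\Z)$ is freely generated by the class of $\sO(1)$, and the torsion subgroup of $H^3(X,\Z)$ is $\Z/2$. Kodaira vanishing and the exponential sequence identify these two groups with $\Pic X$ and $\Br(X)$.
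\end{proof}

We now parametrize the subspaces $\Lambda$. Let $L\subset\QF_k$ be a net, that is, a subspace of dimension three, and let $C\subset\PP(L)$ be the plane quartic defined by the determinant. For a triple $\rho=(\rho_1,\rho_2,\rho_3)\in\QF_k^3$, put
$$\Lambda_\rho=\{(q:u_1:u_2:u_3)\mid q-u_1\rho_1-u_2\rho_2-u_3\rho_3\in L\}$$
and $X_\rho=\nu^{-1}(\Lambda_\rho)$. These depend only on $\rho$ modulo $L$. We call $\rho$ \textit{regular} if $\Lambda_\rho$ is regular. The following notion makes sense for a net over any field.

\begin{defn}
A triple $\rho$ is \emph{clean} if $\rho_1,\rho_2,\rho_3$ are linearly independent modulo $L$ and, over the algebraic closure, $L+\langle\rho_1,\rho_2,\rho_3\rangle$ contains no nonzero square of a linear form.
\end{defn}

\begin{prop}\label{prop:bertini}
Suppose that $C$ is a smooth curve. Then all the triples in a dense open subset of $\QF_k^3$ are clean and regular.
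\end{prop}
\begin{proof}
We may assume that $k$ is algebraically closed. The determinant hypersurface is singular at the forms of rank at most two, so $L$ contains no such form apart from $0$. The squares of linear forms thus define a subvariety of dimension at most three in $\PP(\QF_k/L)=\PP^6$. A general plane misses it, so a general $\rho$ is clean. For clean $\rho$, every point of $X_\rho$ has $\rk q\geq2$, and those with $y=0$ have $q\in L$ and $\rk q=3$. Hence $X_\rho\subset T^\circ$.

It remains to show that, for general $\rho$, zero is a regular value of
$$\Psi_\rho\colon U\to\QF_k/L,\qquad(\varphi,y)\mapsto\varphi^2-\textstyle\sum y_j^2\rho_j.$$
Consider first a zero with $y=0$. The map $\varphi\mapsto\varphi^2$ is $\GL_4$-equivariant and the forms of rank three are a single orbit. So the image of its differential is the tangent hyperplane to the determinant hypersurface at $q$. This hyperplane does not contain $L$, because $C$ is smooth. Therefore $\Psi_\rho$ is submersive at this point for every $\rho$.

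Where $y\neq0$, the map $(\varphi,y,\rho)\mapsto\Psi_\rho(\varphi,y)$ is a submersion, as one sees by varying $\rho$ alone. Its zero scheme is smooth, and generic smoothness of its projection to $\QF_k^3$ completes the proof.
\end{proof}

The points of $X_\rho$, and the values of $\Az$ on them, have a simple description.

\begin{prop}\label{prop:points}
Let $\rho$ be regular and let $D$ be a quaternion algebra over a field $K\supset k$. There is a point $x\in X_\rho(K)$ with $\Az(x)\cong D$ if and only if, for some nonzero $(\ell,y)\in(L\otimes_kK)\times K^3$, the form
\begin{equation}\label{eq:q}
q=\ell+y_1^2\rho_1+y_2^2\rho_2+y_3^2\rho_3
\end{equation}
comes from $D$.
\end{prop}
\begin{proof}
By Hilbert's Theorem 90, a $G$-torsor over $K$ is determined up to isomorphism by its quaternion algebra. Let $P$ be the torsor corresponding to $D$. The $K$-points of $T^\circ$ over which the fibre of $U$ is isomorphic to $P$ are exactly the images of the $K$-points of the twist of $U$ by $P$. This twist is the open subset of $\Hom(K^4,D^0)\times\Aff^3$ defined by the same conditions on $(\varphi^2,y)$ as $U$.

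A point of the twist maps to $X_\rho$ if and only if $\varphi^2$ has the form (\ref{eq:q}), and then $(\ell,y)\neq0$. Conversely, a solution of (\ref{eq:q}) with $q=\varphi^2$ and $(\ell,y)\neq0$ is semistable and maps to $X_\rho$. Since $X_\rho\subset T^\circ$, it lies in the twist of $U$.
\end{proof}

\begin{remark}
A form of rank three corresponds to two geometric $\PGL_2$-orbits in $H$. Counting also the signs of the $y_j$, and dividing by $-1\in\Gm$, one finds that $\nu$ presents $X_\rho$ as a cover of degree eight of the quartic $\{\det q=0\}\subset\Lambda_\rho$. Hence $(-2K_{X_\rho})^4=32$, that is, $(-K_{X_\rho})^4=2$. The fourfolds of \cite{OR} have anticanonical degree $10$.
\end{remark}

\section{Fano fourfolds with no point of odd degree}\label{sec:arith}

We begin by fixing the net. Consider the lattice $W\cong\Z^4$ of the forms
\begin{multline*}
q_{a,b,c,d}=a(x_1^2+x_2^2)+b(x_3^2+x_4^2)+(2c-a-b)x_1x_3+(a-c+d)x_1x_4\\
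+(c-b-d)x_2x_3+(d-a-b)x_2x_4 .
\end{multline*}
The parameters $a,b,d,c$ can be read off in turn from the coefficients of $x_1^2$, $x_3^2$, $x_2x_4$ and $x_1x_4$, so $W$ is a direct summand of $\QF$. All its members vanish at the points
$$P_1=(i,1,0,0),\qquad P_2=(0,0,i,1),\qquad P_3=(1,-1-i,-i,-1-i)$$
of $\Z[i]^4$, and at their complex conjugates $P_j^\sigma$. From now on, $L\subset W$ is the kernel of the linear form
$$h=3(a+b+c)-2d.$$
It is a direct summand of $\QF$ of rank three, so it gives a net $L_F\subset\QF_F$ over every field $F$.

\begin{prop}\label{prop:net}
The lattice $L$ has the following properties.
\begin{enumerate}[\rm(i)]
\item The quartic $C\subset\PP(L_\Q)$ is a smooth curve.
\item Every nonzero member of $L_\R$ has signature $(2,2)$.
\item If $F$ is a finite field, no nonzero member of $L_F$ is a norm form.
\end{enumerate}
\end{prop}
\begin{proof}
Let $e_1,e_2,e_3$ be the elementary symmetric functions of $a,b,c$. The Hessian matrix of $q_{a,b,c,d}$ has diagonal blocks $2aI$ and $2bI$, and off-diagonal block
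$$B=\begin{pmatrix}2c-a-b&a-c+d\\ c-b-d&d-a-b\end{pmatrix}.$$
Its determinant is
$$\det(4abI-B^{\mathsf T}B)=(d^2+e_1^2-5e_2)^2+4e_3(4d-3e_1).$$
Substituting $d=3e_1/2$ and multiplying by $16$, we obtain the equation of $C$:
$$\Phi(a,b,c)=(13e_1^2-20e_2)^2+192\,e_1e_3.$$

(i) Where $a,b,c$ are distinct, $e_1,e_2,e_3$ are local coordinates. The vanishing of the derivatives of $\Phi$ with respect to $e_3$, $e_2$ and $e_1$ gives successively $e_1=0$, $e_2=0$ and $e_3=0$, which is impossible. By symmetry, it remains to exclude a singular point on the line $b=c$. There is none, because
$$\Phi(a,b,b)=(13a^2+16ab+16b^2)(13a^2+8ab+64b^2)$$
has four distinct zeros.

(ii) We claim that $\Phi>0$ on $\R^3\smallsetminus\{0\}$. If $e_1=0$, then $e_2<0$ and $\Phi=400e_2^2$. Otherwise we may scale so that $(a,b,c)=(1+s_1,1+s_2,1+s_3)$ with $\sum s_j=0$. Put $r=\frac12\sum s_j^2$. Then $e_2=3-r$ and $e_3=1-r+s_1s_2s_3$, so
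$$\Phi=3825+1704r+400r^2+576\,s_1s_2s_3.$$
This is positive, since $|s_1s_2s_3|\leq r^{3/2}\leq(r+r^2)/2$. The signature is therefore constant on the connected set $L_\R\smallsetminus\{0\}$. As this set is stable under $q\mapsto-q$, the signature is $(2,2)$.

(iii) Let $q=\psi\psi^\sigma\in L_F$. Suppose first that $F$ has odd characteristic and contains a square root of $-1$. Then $P_1,P_1^\sigma,P_2,P_2^\sigma$ reduce to a basis of $F^4$. At each of these vectors the value of $\psi$ has norm zero, so $\psi=0$.

In all the other cases the characteristic is $2$ or is congruent to $3$ modulo $4$, and there is a ring homomorphism $\Z[i]\to F'$ commuting with the conjugations. For each $j$, the equality $q(P_j)=0$ shows that $\psi$ vanishes at $P_j$ or at $P_j^\sigma$. After exchanging $\psi$ and $\psi^\sigma$ if necessary, $\psi$ vanishes on one of the four triples $(P,P',P'')$ listed below. For each of them put $m(x)=\det(P,P',P'',x)$. The form $mm^\sigma$ belongs to $W$ and has the following coordinates.
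$$\begin{array}{c|c|c}
(P,P',P'')&mm^\sigma&(a,b,c,d)\\ \hline
(P_1,P_2,P_3)&(x_1+x_4)^2+(x_2-x_3)^2&(1,1,1,2)\\
(P_1^\sigma,P_2,P_3)&(x_1+2x_3-x_4)^2+(x_2-x_3-2x_4)^2&(1,5,5,2)\\
(P_1,P_2^\sigma,P_3)&(x_1-2x_2+x_4)^2+(2x_1+x_2+x_3)^2&(5,1,5,2)\\
(P_1,P_2,P_3^\sigma)&(x_1{+}2x_2{-}2x_3{-}x_4)^2+(2x_1{-}x_2{-}x_3{+}2x_4)^2&(5,5,1,2)
\end{array}$$
So $h(mm^\sigma)$ is $5$ or $29$. Both primes are congruent to $1$ modulo $4$, hence $h(mm^\sigma)\neq0$ in $F$. In particular $m\neq0$ over $F'$, so the three points remain independent and $\psi=\lambda m$ for some $\lambda\in F'$. Now $0=h(q)=\lambda\lambda^\sigma h(mm^\sigma)$ forces $\lambda=0$.
\end{proof}

For the rest of the paper $k$ is a number field with a fixed real place $v_0$, and the constructions of Section~\ref{sec:geom} are applied to the net $L_k$. We cannot expect a general integral triple to remain clean modulo every prime. The idea is to let a single square appear at finitely many primes, and then to change the triple, without changing its span, so that the nonsquare multiples occurring in Lemma~\ref{lem:division} are never of the form (\ref{eq:q}).

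\begin{prop}\label{prop:choice}
There exists a regular triple $\rho\in\QF_\oo^3$ with the following properties.
\begin{enumerate}[\rm(a)]
\item The forms $\rho_j$ are negative definite at $v_0$ and positive definite at all the other real places.
\item At every finite place $v$, the reductions $\bar\rho_j$ are independent modulo $L_{\F_v}$. If $\bar\rho$ is not clean, then $\F_v$ has odd characteristic and there is a linear form $m$ over $\F_v$ such that $\bar\rho_1\equiv m^2$ modulo $L_{\F_v}$ and, over $\overline\F_v$, the only squares of linear forms in $L+\langle\bar\rho_1,\bar\rho_2,\bar\rho_3\rangle$ are the multiples of $m^2$.
\item $X_\rho(k_v)\neq\emptyset$ for every finite place $v$.
\end{enumerate}
\end{prop}
\begin{proof}
Regard triples as points of $\Aff^{30}_\oo$. The triples which are not clean form a closed subset $Y$. Indeed $Y$ is the projection of the closed subset of $\Aff^{30}\times\PP^3$ on which $\rho_1,\rho_2,\rho_3,m^2$ are dependent modulo $L$. Let $Z\subset Y$ be the closure of the constructible set of triples which are dependent modulo $L$, or for which $L+\langle\rho_1,\rho_2,\rho_3\rangle$ geometrically contains two nonproportional squares. Lemmas~\ref{lem:codim} and~\ref{lem:local} below show that $Z$ satisfies the hypotheses of Lemma~\ref{lem:sieve}.

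Since $C$ is a smooth plane curve, the Weil bound and Hensel's lemma give $C(k_v)\neq\emptyset$ for almost all $v$. Let $S$ consist of the places above $2$ and the finite places with $C(k_v)=\emptyset$. For $v\in S$, let $\Omega_v$ be the open set of Lemma~\ref{lem:local}. For $v$ real, let $\Omega_v$ be the cone described in (a). By Lemma~\ref{lem:sieve} and Proposition~\ref{prop:bertini}, there is a clean and regular triple $\rho'\in\QF_\oo^3$ which belongs to all the $\Omega_v$ and whose reduction is outside $Z$ at every finite place not in $S$.

Let $S'$ be the set of places at which the reduction of $\rho'$ is not clean. It is finite, because $Y$ is closed and $\rho'$ is clean over $k$. It is disjoint from $S$ by the choice of the $\Omega_v$. Let $v\in S'$. Since $\bar\rho'\in Y\smallsetminus Z$, the forms $\bar\rho'_j$ are independent modulo $L$, and there is exactly one point $[m]\in\PP^3(\overline\F_v)$ with $m^2\in L+\langle\bar\rho'_1,\bar\rho'_2,\bar\rho'_3\rangle$. By uniqueness we can take $m$ to be defined over $\F_v$. By Proposition~\ref{prop:net}(iii), $m^2\notin L_{\F_v}$. So there is a matrix $g_v\in\SL_3(\F_v)$ whose first column gives the coordinates of $m^2$ modulo $L$ in terms of the $\bar\rho'_j$.

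Consider the matrices $g\in\SL_3(\oo)$ which reduce to $g_v$ at each $v\in S'$, are close enough to the identity that $\rho'g\in\Omega_v$ at each $v\in S$, and have nonnegative entries at all real places. They are Zariski dense in $\SL_3$ by Lemma~\ref{lem:positive}. Regularity of $\rho'g$ is a Zariski open condition on $g$, and it holds at the identity. Hence $\rho=\rho'g$ is regular for one of these matrices.

Property (a) holds because the columns of $g$ are nonzero and nonnegative. The triples $\rho$ and $\rho'$ have the same span modulo every prime, so (b) follows from the choice of the $g_v$. For $v\in S$, property (c) follows from $\rho\in\Omega_v$ and Proposition~\ref{prop:points}, with $y=(1,0,0)$. For $v\notin S$, a point of $C(k_v)$ gives a form of rank three in $L_{k_v}$. By Remark~\ref{rem:forms} a nonzero multiple of it comes from a quaternion algebra, and Proposition~\ref{prop:points} applies with $y=0$.
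\end{proof}

\noindent Here are the two lemmas required in the previous proof.

\begin{lemma}\label{lem:codim}
The set $Z_k$ has codimension at least two in $\Aff^{30}_k$.
\end{lemma}
\begin{proof}
We work over $\overline k$. Since $\QF/L$ has rank seven, the triples which are dependent modulo $L$ have codimension five. The others form a fibre bundle over the Grassmannian of planes in $\PP^6$, which has dimension $12$. Two nonproportional squares are independent modulo $L$, because $C$ is smooth and so $L$ has no nonzero member of rank at most two. Pairs of squares up to scalars depend on six parameters, and planes containing a given line depend on four. The planes containing two such squares thus form a set of dimension at most $10$.
\end{proof}

\begin{lemma}\label{lem:local}
For every finite place $v$ there is a nonempty open set $\Omega_v\subset\QF_{\oo_v}^3$ such that, for all $\rho\in\Omega_v$, the reduction $\bar\rho$ is clean and some form in $\rho_1+L_{k_v}$ comes from $M_2(k_v)$.
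\end{lemma}
\begin{proof}
Let $p$ be the residue characteristic. We first find a subspace $E\subset\QF_{\F_p}$ of dimension six which contains $L_{\F_p}$ and a monomial $x_rx_s\notin L_{\F_p}$ with $r\neq s$, and which geometrically contains no nonzero square.

If $p$ is odd, let $E$ be spanned by $x_1^2+x_2^2$, $x_3^2+x_4^2$ and the four monomials $x_rx_s$ with $r\leq2<s$. It contains $L_{\F_p}$, and at least one of the four monomials is outside $L_{\F_p}$. Its members vanish at the basis $P_1,P_1^\sigma,P_2,P_2^\sigma$, so no nonzero member is a square. If $p=2$, the squares form the linear space $\Sigma$ spanned by the $x_j^2$, and $L_{\F_2}\cap\Sigma=0$ by Proposition~\ref{prop:net}(iii). Choose a monomial $x_rx_s$ outside the seven-dimensional space $L_{\F_2}+\Sigma$, and let $E$ be a complement of $\Sigma$ containing $L_{\F_2}$ and $x_rx_s$.

The members of $L_\Q$ do not all vanish on the line $x_r=x_s=0$, since otherwise the equation of $C$ would be a square. So there are $\ell\in L$ and a nonzero integral linear form $n$ in the other two variables such that $\ell$ does not vanish at the point $x_r=x_s=n=0$. This point is the vertex of the rank three form
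$$\rho_1^0=x_rx_s+p^2n^2=-\det\begin{pmatrix}pn&x_r\\ x_s&-pn\end{pmatrix},$$
which comes from $M_2(k_v)$. Complete $\rho_1^0$ to an integral triple $\rho^0$ whose reduction gives a basis of $E/L_{\F_p}$. All triples close to $\rho^0$ have the same reduction, which is clean.

The derivative of $\det(\rho_1^0+t\ell)$ at $t=0$ is a nonzero multiple of the value of $\ell$ at the vertex, so it is not zero. By the implicit function theorem, for $\rho_1$ close to $\rho_1^0$ there is a small $t\in k_v$ such that $\rho_1+t\ell$ has rank three. A form of rank three close enough to $\rho_1^0$ is equivalent to it over $k_v$, and hence comes from $M_2(k_v)$. So we can take for $\Omega_v$ a small neighbourhood of $\rho^0$.
\end{proof}

We can now compute all the local invariants of $\Az$.

\begin{prop}\label{prop:invariants}
Let $\rho$ be as in Proposition~\ref{prop:choice}. Let $K/k$ be a finite extension, $w$ a place of $K$ and $x\in X_\rho(K_w)$. Then $\Az(x)$ is a division algebra if and only if $w$ is a real place above $v_0$.
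\end{prop}
\begin{proof}
Put $D=\Az(x)$. By Proposition~\ref{prop:points}, some form $q=\ell+\sum y_j^2\rho_j$ with $(\ell,y)\neq0$ comes from $D$. There is nothing to prove if $w$ is complex.

Let $w$ be real and above $v_0$. If $\ell=0$, then $q$ is negative definite. If $\ell\neq0$, then $\ell$ is negative definite on a plane by Proposition~\ref{prop:net}(ii), and so is $q$. In both cases $q$ has at least two negative eigenvalues, so $D\cong\Ham$ by Remark~\ref{rem:forms}. At any other real place the same argument gives at least two positive eigenvalues, so $D$ is split.

Let $w$ be finite, with valuation ring $O$, uniformizer $\pi$ and residue field $F$, and suppose that $D$ is a division algebra. We may replace $(\ell,y)$ by $(t^2\ell,ty)$ for any $t\in K_w^*$. So we can assume that $\ell\in L_O$ and $y\in O^3$, and that either $\bar y\neq0$ or $\ell\notin\pi^2L_O$.

If $\bar y=0$, then $q\equiv\ell$ modulo $\pi^2$. According as $\ell$ is or is not divisible by $\pi$, the reduction of $q/\pi$ or of $q$ is a nonzero member of $L_F$. It is a norm form by Lemma~\ref{lem:division}, and this contradicts Proposition~\ref{prop:net}(iii).

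If $\bar y\neq0$, then $\bar q\neq0$, because the $\bar\rho_j$ are independent modulo $L_F$. By Lemma~\ref{lem:division}(i), $\bar q$ is a multiple of a square, so $\bar\rho$ is not clean. By property (b), $F$ has odd characteristic and $\bar q=\delta m^2$, with $m^2\equiv\bar\rho_1$ modulo $L_F$. The same lemma shows that $\delta$ is a nonsquare in $F$. On the other hand
$$\delta\bar\rho_1\equiv\bar q\equiv\bar y_1^2\bar\rho_1+\bar y_2^2\bar\rho_2+\bar y_3^2\bar\rho_3\pmod{L_F},$$
so $\delta=\bar y_1^2$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\rho$ as in Proposition~\ref{prop:choice} and put $X=X_\rho$. By Proposition~\ref{prop:fano}, $X$ is a Fano fourfold satisfying (i).

Statement (ii) is clear at complex places, and it is property (c) at finite places. Let $v$ be real, fix $\ell\neq0$ in $L$, and let $\lambda_1(t)\geq\dots\geq\lambda_4(t)$ be the eigenvalues of $\rho_1+t\ell$. For large $t$ we have $\lambda_2(t)>0>\lambda_3(t)$. If $v=v_0$, then $\lambda_1(0)<0$, so $\lambda_1(t)=0$ for some $t$, and the corresponding form comes from $\Ham$ by Remark~\ref{rem:forms}. If $v\neq v_0$, then $\lambda_3(0)>0$, so $\lambda_3(t)=0$ for some $t$, and the corresponding form comes from $M_2(\R)$. In both cases Proposition~\ref{prop:points} gives a point of $X(k_v)$.

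Let $K/k$ have odd degree. The number of real places of $K$ above $v_0$ is then odd. By Proposition~\ref{prop:invariants}, every family of points $x_w\in X(K_w)$ satisfies
$$\sum_w\inv_w\Az(x_w)=\tfrac12.$$
Comparing this with (\ref{eq:reciprocity}) over $K$ gives $X(K)=\emptyset$, which is (iii).

The case $K=k$ shows that $\Az$ obstructs the Hasse principle, so its class does not come from $\Br(k)$. By (\ref{eq:injection}) and Proposition~\ref{prop:fano}, this class generates $\Br(X)/\Br(k)\cong\Br(\overline X)\cong\Z/2$. In particular it is transcendental.
\end{proof}

\begin{remark}
The same family contains fourfolds over $\Q$ which have a rational point and fail weak approximation. Take $\rho_1$ negative definite, $\rho_2$ positive definite, and $\rho_3$ in the $\GL_4(\Q)$-orbit of $x_1x_2+x_3^2$. Every coset of $L_\C$ contains a singular form, so these triples are Zariski dense modulo $L$, and one of them is regular. Then $X_\rho$ has a rational point, with $y=(0,0,1)$. The eigenvalue argument above, applied to $\rho_1$ and to $\rho_2$, shows that $\Az$ takes both possible values on $X_\rho(\R)$. Changing the rational point at the real place only, we obtain an adelic point whose invariants add up to $\frac12$. It cannot be approximated by rational points.
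\end{remark}

\end{document}
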